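\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\calE}{\mathcal E}
\newcommand{\calM}{\mathcal M}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\ddc}{dd^c}

\title{Morse integrals and volumes of transcendental classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on any compact complex manifold, a positive lower bound for the index zero Morse integrals in a real $(1,1)$-class produces a closed positive current with at least that much Monge--Amp\`ere mass. We deduce the transcendental Morse inequality $\vol(\alpha-\beta)\geq \alpha^n-n\alpha^{n-1}\cdot\beta$ for nef classes on compact K\"ahler manifolds, and hence the duality between the pseudoeffective and movable cones, both conjectured by Boucksom, Demailly, P\u{a}un and Peternell. We also prove Demailly's formula for the volume as an infimum of Morse integrals, for all classes on compact K\"ahler manifolds and for line bundles on all compact complex manifolds. Finally, we prove the strong transcendental Morse inequality for forms with at most one negative eigenvalue.
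\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $X$ be a compact complex manifold of dimension $n$, and let $\alpha$ be a real $(1,1)$-class on $X$. Following Boucksom \cite{Boucksom}, the \emph{volume} of $\alpha$ is
\begin{equation}
\label{eq:vol}
\vol(\alpha)=\sup_T\int_X T_{\ac}^n,
\end{equation}
where $T$ runs over the closed positive currents in $\alpha$ and $T_{\ac}$ is the absolutely continuous part of $T$. The volume is zero if there is no such current. This paper is concerned with lower bounds for the volume.

Such bounds are classical for line bundles. Demailly's holomorphic Morse inequalities \cite{DemaillyMorse} bound the volume from below by a curvature integral, and for the classes $\alpha,\beta$ of two nef line bundles on a projective manifold one has Siu's inequality \cite{Siu}
\begin{equation}
\label{eq:morse}
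\vol(\alpha-\beta)\geq \alpha^n-n\,\alpha^{n-1}\cdot\beta .
\end{equation}
Both proofs count sections, so neither applies to a transcendental class. Boucksom, Demailly, P\u{a}un and Peternell conjectured that \eqref{eq:morse} holds for arbitrary nef classes \cite[Conjecture 10.1 (ii)]{BDPP}. This is the step needed to extend their duality between pseudoeffective and movable classes to K\"ahler manifolds \cite[Conjecture 2.3]{BDPP}.

Building on work of Chiose \cite{Chiose} and Xiao \cite{Xiao}, Popovici \cite{PopoviciBig} proved on compact K\"ahler manifolds that $\alpha-\beta$ is big whenever the right side of \eqref{eq:morse} is positive. Witt Nystr\"om \cite{WittNystrom} proved \eqref{eq:morse} when $X$ is projective. His proof concentrates a K\"ahler form along an ample divisor, whereas a K\"ahler manifold may contain no divisor at all.

A related question concerns the converse of the Morse inequalities. For a real $(1,1)$-form $\theta$, write $\theta_+^n$ for the form that equals $\theta^n$ where $\theta$ is positive definite and vanishes elsewhere. Set
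\begin{equation}
\label{eq:m}
m(\alpha)=\inf_{\theta}\int_X\theta_+^n,
\end{equation}
where $\theta$ runs over the smooth forms in $\alpha$. Demailly asked whether $m(\alpha)$ equals the volume, and proved that it does for line bundles on projective manifolds \cite{DemaillyRiemann, DemaillyConverse}.

\subsection*{Main Results}
\begin{enumerate}[label={\upshape(\roman*)}]

\item On every compact complex manifold, $\vol(\alpha)\geq m(\alpha)$. More precisely, if $m(\alpha)>0$ and $\mu$ is a smooth volume form of mass $m(\alpha)$, then $\alpha$ contains a closed positive current with $T_{\ac}^n\geq\mu$ (Theorem~\ref{thm:current}).

\item Demailly's formula $\vol=m$ holds for line bundles on every compact complex manifold (Corollary~\ref{cor:line}), and for all classes on a compact K\"ahler manifold (Theorem~\ref{thm:formula}).

\item If a smooth closed real $(1,1)$-form $\theta$ on a compact complex manifold has at most one negative eigenvalue at each point, then its class has volume at least $\int_X\theta^n$. Moreover, \eqref{eq:morse} holds on every compact complex manifold for classes of smooth semipositive forms (Theorem~\ref{thm:general}).

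\item Inequality \eqref{eq:morse} holds for all nef classes on a compact K\"ahler manifold (Theorem~\ref{thm:morse}).

\item On a compact K\"ahler manifold, the volume is continuously differentiable on the big cone (Theorem~\ref{thm:diff}), and the pseudoeffective cone is dual to the movable cone (Theorem~\ref{thm:duality}).
\end{enumerate}

The first part of (iii) is a case of the volume bound in the strong form of the conjecture \cite[Conjecture 10.1 (i)]{BDPP}. We do not prove the strong form in general, see Remark~\ref{rem:scope}.

The proof has two independent steps. First, we reduce the existence of a current with $T_{\ac}^n\geq\mu$ to an inequality for Gauduchon metrics (Proposition~\ref{prop:criterion}). We check this inequality by solving a \emph{linear} equation, whose solution we use as a competitor in \eqref{eq:m}. Second, we bound the Morse integral of \emph{every} smooth form in the class from below, by using its potential as the obstacle for an envelope (Proposition~\ref{prop:envelope}). The first step refines Lamari's Hahn--Banach criterion \cite{Lamari}, which also underlies \cite{Chiose, Xiao, PopoviciBig}. The idea of estimating a difference of forms on the contact set of an envelope is due to Witt Nystr\"om \cite{WittNystrom}. Because of the first step, we never have to compare two contact sets, and so no divisor is needed.

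Sections~\ref{sec:currents} and~\ref{sec:envelopes} develop these two tools. We apply them to arbitrary compact complex manifolds in Section~\ref{sec:complex}, to volumes on K\"ahler manifolds in Section~\ref{sec:kahler}, and to the movable cone in Section~\ref{sec:movable}.

\section{Preliminaries on positive currents}
\label{sec:currents}

This section fixes notation and gives a criterion for a class to contain a current of large Monge--Amp\`ere mass. Throughout, $X$ is a compact connected complex manifold of dimension $n\geq1$, and $\ddc=\frac{i}{2\pi}\partial\bar\partial$. All forms, currents and functions are real.

A \emph{class} is a smooth closed $(1,1)$-form modulo the forms $\ddc u$ with $u$ smooth. The class of $\theta$ is denoted by $[\theta]$, and a current lies in $[\theta]$ if it equals $\theta+\ddc\psi$ for a distribution $\psi$. When $X$ is K\"ahler, the space of classes is $H^{1,1}(X,\RR)$. A \emph{Hermitian form} is a smooth positive definite $(1,1)$-form, not necessarily closed. An $(n-1,n-1)$-form $\Omega$ is \emph{strictly positive} if, at each point, $A\wedge\Omega>0$ for every nonzero $(1,1)$-form $A\geq0$. By Gauduchon's theorem \cite{Gauduchon}, $X$ carries a smooth strictly positive $\Omega$ with $\ddc\Omega=0$.

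We begin with some linear algebra.

\begin{lemma}
\label{lem:linear}
Fix a point of $X$ and a positive $(n,n)$-form $\mu$ at that point. Let $G$ be the set of positive definite $(1,1)$-forms $g$ with $g^n=\mu$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item For every $(1,1)$-form $A\geq0$,
$$\left(\frac{A^n}{\mu}\right)^{1/n}=\inf_{g\in G}\frac{A\wedge g^{n-1}}{\mu}.$$

\item Every strictly positive $(n-1,n-1)$-form can be written uniquely as $\Omega=fg^{n-1}$ with $f>0$ and $g\in G$. Both $f$ and $g$ depend smoothly on $(\Omega,\mu)$, and $f$ is a concave function of $\Omega$.

\item For all $(1,1)$-forms $A,B\geq0$,
$$(A-B)_+^n\geq A^n-nA^{n-1}\wedge B.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $(1,1)$-forms with Hermitian matrices in such a way that $A^n=\det(A)\mu$. For $g\in G$ we then have $A\wedge g^{n-1}=\frac1n\tr(g^{-1}A)\mu$. By the arithmetic--geometric mean inequality, the left side of (i) is at most the right side. If $A>0$, equality is attained when $g$ is proportional to $A$. In general, the infimum for $A$ is at most the infimum for $A+\epsilon I$, and we let $\epsilon\to0$.

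For (ii), there is a unique positive definite matrix $H$ such that $A\wedge\Omega=\frac1n\tr(HA)\mu$ for all $A$. The only solution is $f=(\det H)^{1/n}$ and $g=fH^{-1}$. By (i) we have $f=\min_{\gamma\in G}(\gamma\wedge\Omega)/\mu$, which is concave in $\Omega$.

For (iii), the right side is nonpositive if $A$ is degenerate. Otherwise, let $b_1,\dots,b_n\geq0$ be the eigenvalues of $B$ with respect to $A$. The right side is $(1-\sum b_i)A^n$, so we may assume that $\sum b_i<1$. Then $A-B>0$ and $\prod(1-b_i)\geq1-\sum b_i$.
\end{proof}

The next lemma is standard.

\begin{lemma}
\label{lem:trace}
Let $g$ be a Hermitian form on $X$. Every class contains a smooth form $\theta$ such that $\theta\wedge g^{n-1}=c\,g^n$ for a constant $c\in\RR$.
\end{lemma}

\begin{proof}
The operator $Lu=(\ddc u\wedge g^{n-1})/g^n$ has the principal symbol of a Laplacian, so it is elliptic of index zero. By the maximum principle its kernel consists of the constants. Hence its image has codimension one in $C^\infty(X)$. Since $Lu\leq0$ at a maximum of $u$ and $Lu\geq0$ at a minimum, the image contains no nonzero constant. Thus $C^\infty(X)=L(C^\infty(X))\oplus\RR$. Given a smooth form $\theta_0$ in the class, write $(\theta_0\wedge g^{n-1})/g^n=c-Lu$ and take $\theta=\theta_0+\ddc u$.
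\end{proof}

Lamari \cite{Lamari} showed that a class contains a positive current if it pairs nonnegatively with all $\ddc$-closed strictly positive $(n-1,n-1)$-forms. We need a quantitative version.

\begin{proposition}
\label{prop:criterion}
Let $\theta$ be a smooth closed $(1,1)$-form and let $\mu$ be a smooth positive volume form on $X$. Assume that
\begin{equation}
\label{eq:test}
\int_X\theta\wedge fg^{n-1}\geq\int_Xf\mu
\end{equation}
for every Hermitian form $g$ and every smooth function $f>0$ such that $g^n=\mu$ and $\ddc(fg^{n-1})=0$. Then $[\theta]$ contains a closed positive current $T$ with $T_{\ac}^n\geq\mu$ almost everywhere.
\end{proposition}

\begin{proof}
Let $V$ be the Fr\'echet space of smooth $(n-1,n-1)$-forms. Let $V_+\subset V$ be the open convex cone of strictly positive forms, and let $K\subset V$ be the kernel of $\ddc$. For $\Omega\in V_+$, write $\Omega=fg^{n-1}$ with $g^n=\mu$ and set $q(\Omega)=\int_Xf\mu$. By Lemma~\ref{lem:linear} (ii), $q$ is continuous and concave. Hence
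$$U=\{(\Omega,t)\in V_+\times\RR : t<q(\Omega)\}$$
is a nonempty open convex subset of $V\times\RR$. By \eqref{eq:test}, it is disjoint from the linear subspace
$$W=\Big\{\Big(\Omega,\int_X\theta\wedge\Omega\Big):\Omega\in K\Big\}.$$
The Hahn--Banach theorem gives a continuous linear functional on $V\times\RR$ that vanishes on $W$ and is positive on $U$. Write it as $(\Omega,t)\mapsto T(\Omega)-at$, where $T$ is a $(1,1)$-current and $a\in\RR$.

Letting $t\to-\infty$ shows that $a\geq0$. If $a=0$, then $T$ vanishes on $K$ and is positive on $V_+$, which contradicts Gauduchon's theorem. We may therefore normalize $a=1$, and we obtain
\begin{equation}
\label{eq:separate}
T\geq q\ \text{ on } V_+,\qquad T-\theta=0\ \text{ on } K.
\end{equation}

The image of $\ddc$ on $V$ contains the image of the elliptic operator $f\mapsto\ddc(fg^{n-1})$, for any fixed Hermitian form $g$. The latter image is closed and of finite codimension among smooth $(n,n)$-forms, so $\ddc V$ is closed. By \eqref{eq:separate} and the open mapping theorem, $T-\theta$ factors through a continuous functional on $\ddc V$. Extend this functional to a distribution $\psi$. Then $T=\theta+\ddc\psi$, so $T$ is closed and lies in $[\theta]$. It is positive because $q>0$ on $V_+$.

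Fix a Hermitian form $g$ with $g^n=\mu$. Applying \eqref{eq:separate} to $fg^{n-1}$ for all smooth $f>0$, we find that $T\wedge g^{n-1}\geq\mu$ as measures. Taking absolutely continuous parts gives
$$T_{\ac}\wedge g^{n-1}\geq\mu\quad\text{almost everywhere.}$$
Let $g$ run through a countable family whose values are dense in $G$ at every point of $X$. Outside a single null set the last inequality holds for the whole family, and Lemma~\ref{lem:linear} (i) yields $T_{\ac}^n\geq\mu$.
\end{proof}

\section{Preliminaries on envelopes}
\label{sec:envelopes}

Let $\gamma$ be a Hermitian form and let $u$ be a smooth function on $X$. A quasi-plurisubharmonic function $v$ is \emph{$\gamma$-psh} if $\gamma+\ddc v\geq0$. The \emph{envelope} of $u$ is
$$P_\gamma(u)=\sup\{v : v\text{ is $\gamma$-psh and }v\leq u\}.$$
Constants are $\gamma$-psh, so
\begin{equation}
\label{eq:bounded}
\min_Xu\leq P_\gamma(u)\leq u.
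\end{equation}
We use the following regularity theorem: \emph{$P_\gamma(u)$ is a $\gamma$-psh function of class $C^{1,1}$.} It is due to Chu and Zhou \cite{ChuZhou} for Hermitian forms, and independently to Tosatti \cite{Tosatti} for K\"ahler forms, after Berman's Laplacian estimate \cite{Berman}. In particular, $\ddc P_\gamma(u)$ has bounded measurable coefficients, and we form wedge products pointwise almost everywhere.

A function $w$ of class $C^{1,1}$ is a limit of smooth functions in $W^{2,n}$. Hence Stokes' theorem gives
\begin{equation}
\label{eq:stokes}
\int_X(\theta+\ddc w)^k\wedge\eta=\int_X\theta^k\wedge\eta
\end{equation}
for smooth closed forms $\theta$ and $\eta$ of bidegrees $(1,1)$ and $(n-k,n-k)$.

The following properties of the envelope are well known. We include the short argument.

\begin{lemma}
\label{lem:contact}
Let $w=P_\gamma(u)$ and $A=\gamma+\ddc w$. Then $\ddc w=\ddc u$ almost everywhere on $\{w=u\}$, and $A^n=0$ almost everywhere on $\{w<u\}$.
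\end{lemma}

\begin{proof}
The function $u-w$ attains its minimum at each point of $\{w=u\}$, so its first derivatives vanish there. They are Lipschitz, hence their derivatives vanish almost everywhere on that set.

At almost every point, $w$ has a second order Taylor expansion that computes $\ddc w$, and $A\geq0$. Suppose that $w<u$ and $A>0$ at such a point. Choose coordinates $z$ centered there and let $p$ be the quadratic Taylor polynomial of $w$. Fix $\delta>0$ such that $p-\delta|z|^2$ is $\gamma$-psh near $0$. For small $r>0$, the function $v=p+\delta(r^2/2-|z|^2)$ satisfies $v<u$ on $\{|z|\leq r\}$ and $v<w$ on $\{|z|=r\}$. Replacing $w$ by $\max(v,w)$ on this ball gives a $\gamma$-psh function that is at most $u$ and exceeds $w$ at $0$. This contradicts the definition of $w$.
\end{proof}

For $(1,1)$-forms $S$ and $B$, set
$$Q(S,B)=(S+B)^n-n(S+B)^{n-1}\wedge B.$$
The next proposition is our lower bound for Morse integrals. Note that $B$ is not required to be closed.

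\begin{proposition}
\label{prop:envelope}
Let $\theta$ be a smooth closed $(1,1)$-form, and let $B$ be a continuous $(1,1)$-form such that $B\geq0$ and $\theta+B\geq0$. Then
$$m([\theta])\geq\inf_{w\in C^{1,1}(X)}\int_XQ(\theta+\ddc w,B).$$
\end{proposition}

\begin{proof}
Fix a smooth function $u$ and a Hermitian form $\omega$. For $0<\epsilon\leq1$, choose a smooth form $B_\epsilon$ with
$$B+\epsilon\omega\leq B_\epsilon\leq B+3\epsilon\omega.$$
Then $\gamma_\epsilon=\theta+B_\epsilon$ is a Hermitian form. Set
$$w_\epsilon=P_{\gamma_\epsilon}(u),\qquad S_\epsilon=\theta+\ddc w_\epsilon,\qquad A_\epsilon=S_\epsilon+B_\epsilon\geq0.$$
We claim that almost everywhere on $X$,
\begin{equation}
\label{eq:pointwise}
(\theta+\ddc u)_+^n\geq A_\epsilon^n-nA_\epsilon^{n-1}\wedge B_\epsilon=Q(S_\epsilon,B_\epsilon).
\end{equation}
By Lemma~\ref{lem:contact}, at almost every point of $\{w_\epsilon=u\}$ we have $\theta+\ddc u=A_\epsilon-B_\epsilon$, and \eqref{eq:pointwise} follows from Lemma~\ref{lem:linear} (iii). At almost every other point $A_\epsilon^n=0$, so the right side is nonpositive. This proves the claim.

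It remains to replace $B_\epsilon$ by $B$. Put $D=B_\epsilon-B$. The difference
$$Q(S_\epsilon,B_\epsilon)-Q(S_\epsilon,B)=A_\epsilon^n-nA_\epsilon^{n-1}\wedge(B+D)-(A_\epsilon-D)^n+n(A_\epsilon-D)^{n-1}\wedge B$$
expands into terms $A_\epsilon^k\wedge\eta$, where $k<n$ and $\eta$ has supremum norm $O(\epsilon)$. Since $A_\epsilon\geq0$, we obtain
\begin{equation}
\label{eq:error}
|Q(S_\epsilon,B_\epsilon)-Q(S_\epsilon,B)|\leq C\epsilon\sum_{k=0}^{n-1}A_\epsilon^k\wedge\omega^{n-k},
\end{equation}
with $C$ independent of $\epsilon$.

On a relatively compact coordinate ball, choose a smooth bounded function $\rho$ such that $\ddc\rho\geq\omega$ and $\ddc\rho\geq\gamma_\epsilon$ for all $\epsilon$. Then $\rho+w_\epsilon$ is plurisubharmonic, and it is bounded independently of $\epsilon$ by \eqref{eq:bounded}. Moreover,
$$A_\epsilon^k\wedge\omega^{n-k}\leq(\ddc(\rho+w_\epsilon))^k\wedge(\ddc\rho)^{n-k}.$$
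By the Chern--Levine--Nirenberg inequality \cite[Chapter III, \S3]{DemaillyBook}, the mass of the right side on a smaller ball is bounded independently of $\epsilon$. Finitely many such smaller balls cover $X$. Integrating \eqref{eq:pointwise} and \eqref{eq:error} therefore gives
$$\int_X(\theta+\ddc u)_+^n\geq\int_XQ(\theta+\ddc w_\epsilon,B)-C_u\epsilon,$$
where $C_u$ depends on $u$ but not on $\epsilon$. Bound the last integral from below by the infimum in the statement, let $\epsilon\to0$, and then take the infimum over $u$.
\end{proof}

\section{Volumes on compact complex manifolds}
\label{sec:complex}

In this section $X$ is not assumed to be K\"ahler. We first show that Morse integrals are the only obstruction to finding positive currents of large mass.

\begin{theorem}
\label{thm:current}
Let $\alpha$ be a class with $m(\alpha)>0$, and let $\mu$ be a smooth positive volume form with $\int_X\mu=m(\alpha)$. Then $\alpha$ contains a closed positive current $T$ with $T_{\ac}^n\geq\mu$ almost everywhere. Consequently, $\vol(\alpha)\geq m(\alpha)$ for every class $\alpha$.
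\end{theorem}

\begin{proof}
We verify \eqref{eq:test}. Let $g$ be a Hermitian form and $f>0$ a smooth function with $g^n=\mu$ and $\ddc(fg^{n-1})=0$. The left side of \eqref{eq:test} is the same for all smooth forms $\theta\in\alpha$. By Lemma~\ref{lem:trace}, we may compute it with a form satisfying
$$\theta\wedge g^{n-1}=c\mu,\qquad c\in\RR.$$
Since $m(\alpha)>0$, the form $\theta$ is positive definite somewhere, so $c>0$. Wherever $\theta$ is positive definite, Lemma~\ref{lem:linear} (i) gives $\theta^n\leq c^n\mu$. Hence
$$m(\alpha)\leq\int_X\theta_+^n\leq c^n\int_X\mu=c^nm(\alpha),$$
and $c\geq1$. It follows that
$$\int_X\theta\wedge fg^{n-1}=c\int_Xf\mu\geq\int_Xf\mu.$$
Proposition~\ref{prop:criterion} now provides $T$. The last assertion follows from \eqref{eq:vol} if $m(\alpha)>0$, and it is trivial if $m(\alpha)=0$.
\end{proof}

This answers Demailly's question for line bundles.

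\begin{corollary}
\label{cor:line}
For every holomorphic line bundle $L$ on a compact complex manifold $X$,
$$\limsup_{k\to\infty}\frac{n!}{k^n}h^0(X,L^{\otimes k})=\inf_h\int_Xc_1(L,h)_+^n,$$
where $h$ runs over the smooth Hermitian metrics on $L$.
\end{corollary}

\begin{proof}
The right side is $m(c_1(L))$. The holomorphic Morse inequality in degree zero \cite{DemaillyMorse} says that the left side is at most $\int_Xc_1(L,h)_+^n$ for each $h$. By Popovici's theorem \cite{PopoviciMass}, on any compact complex manifold the left side equals $\vol(c_1(L))$ as defined in \eqref{eq:vol}. This is at least $m(c_1(L))$ by Theorem~\ref{thm:current}.
\end{proof}

Next we apply Proposition~\ref{prop:envelope}. There are two situations in which the integral of $Q(\theta+\ddc w,B)$ does not depend on $w$: when $B\wedge B=0$, and when $B$ is closed.

\begin{theorem}
\label{thm:general}
Let $X$ be a compact complex manifold.
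\begin{enumerate}[label={\upshape(\roman*)}]
\item If $\theta$ is a smooth closed $(1,1)$-form with at most one negative eigenvalue at each point, then
$$\vol([\theta])\geq m([\theta])\geq\int_X\theta^n.$$

\item If $a$ and $b$ are smooth closed semipositive $(1,1)$-forms, then
$$\vol([a-b])\geq m([a-b])\geq\int_Xa^n-n\int_Xa^{n-1}\wedge b.$$
\end{enumerate}
\end{theorem}

\begin{proof}
In both cases the first inequality is Theorem~\ref{thm:current}.

For (i), let $B$ be the negative part of $\theta$ with respect to a fixed Hermitian form. That is, $B$ is obtained by applying the function $\lambda\mapsto\max(-\lambda,0)$ to the eigenvalues of $\theta$. It is continuous, $B\geq0$ and $\theta+B\geq0$. By assumption $B$ has rank at most one, so $B\wedge B=0$. Hence
$$Q(S,B)=S^n+nS^{n-1}\wedge B-nS^{n-1}\wedge B=S^n$$
for every $S$. By \eqref{eq:stokes}, $\int_XQ(\theta+\ddc w,B)=\int_X\theta^n$ for all $w\in C^{1,1}(X)$, and Proposition~\ref{prop:envelope} gives the claim.

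For (ii), take $\theta=a-b$ and $B=b$. By \eqref{eq:stokes},
\begin{align*}
\int_XQ(\theta+\ddc w,b)&=\int_X(a+\ddc w)^n-n\int_X(a+\ddc w)^{n-1}\wedge b\\
&=\int_Xa^n-n\int_Xa^{n-1}\wedge b,
\end{align*}
and we conclude in the same way.
\end{proof}

\begin{remark}
\label{rem:scope}
The strong form of the conjecture \cite[Conjecture 10.1 (i)]{BDPP} predicts that $\vol([\theta])$ is at least the integral of $\theta^n$ over the set where $\theta$ has at most one negative eigenvalue. Theorem~\ref{thm:general} (i) is the case where this set is all of $X$, and our argument does not cover the other cases. The conjecture also predicts a K\"ahler current in $[\theta]$ when the integral is positive. In the situation of Theorem~\ref{thm:general}, this follows from (V1) below if $X$ is K\"ahler. On a non-K\"ahler manifold we obtain only the currents of Theorem~\ref{thm:current}.
\end{remark}

\section{Volumes on K\"ahler manifolds}
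\label{sec:kahler}

From now on $X$ is K\"ahler. A class is \emph{nef} if it is a limit of K\"ahler classes, and \emph{pseudoeffective} if it contains a closed positive current. The pseudoeffective classes form a closed convex cone $\calE$, whose interior points are the \emph{big} classes. They are the classes that contain a K\"ahler current. We recall two results of Boucksom \cite{Boucksom}.
\begin{enumerate}[label={\upshape(V\arabic*)}]
\item The volume is continuous on $H^{1,1}(X,\RR)$, and it is positive exactly on the big classes.

\item If $\alpha$ is big, then there are modifications $\pi_j:X_j\to X$, K\"ahler classes $\alpha_j$ on the manifolds $X_j$ and effective $\RR$-divisors $E_j$ such that $\pi_j^*\alpha=\alpha_j+[E_j]$ and $\alpha_j^n\to\vol(\alpha)$.
\end{enumerate}
It is immediate from \eqref{eq:vol} that the volume is homogeneous of degree $n$, is invariant under pullback by a modification, and does not decrease when a pseudoeffective class is added.

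\begin{theorem}
\label{thm:morse}
Let $\alpha$ and $\beta$ be nef classes on a compact K\"ahler manifold of dimension $n$. Then
$$\vol(\alpha-\beta)\geq\alpha^n-n\,\alpha^{n-1}\cdot\beta.$$
\end{theorem}

\begin{proof}
Fix a K\"ahler class $\kappa$. For $\epsilon>0$, the classes $\alpha+\epsilon\kappa$ and $\beta+\epsilon\kappa$ contain K\"ahler forms, and their difference is $\alpha-\beta$. Theorem~\ref{thm:general} (ii) gives
$$\vol(\alpha-\beta)\geq(\alpha+\epsilon\kappa)^n-n(\alpha+\epsilon\kappa)^{n-1}\cdot(\beta+\epsilon\kappa).$$
Now let $\epsilon\to0$.
\end{proof}

We turn to Demailly's formula. The inequality $\vol\leq m$ is known, see \cite{BermanDemailly}, and we include a proof based on Lemma~\ref{lem:contact}.

\begin{theorem}
\label{thm:formula}
For every class $\alpha$ on a compact K\"ahler manifold, $\vol(\alpha)=m(\alpha)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:current} and (V1), it suffices to show that $\vol(\alpha)\leq\int_X\theta_+^n$ when $\alpha$ is big and $\theta\in\alpha$ is smooth. Fix $j$ in (V2) and a K\"ahler form $\gamma\in\alpha_j$. By the Poincar\'e--Lelong formula and the $\ddc$-lemma, there is a smooth function $\varphi$ on $X_j\setminus\operatorname{Supp}E_j$ that tends to $+\infty$ along $\operatorname{Supp}E_j$ and satisfies $\gamma+\ddc\varphi=\pi_j^*\theta$.

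The $\gamma$-psh functions with supremum zero form a bounded subset of $L^1(X_j)$, and $\varphi$ is bounded on some ball. Hence there is a constant $C$ such that every $\gamma$-psh function $v\leq\varphi$ satisfies $v\leq C$. Choose a smooth nondecreasing function $\chi$ on $\RR$ such that $\chi(t)\leq t$ for all $t$, $\chi(t)=t$ for $t\leq C+1$, and $\chi$ is constant for large $t$. Then $u=\chi(\varphi)$ extends smoothly to $X_j$.

The envelope $w=P_\gamma(u)$ is at most $C$. Thus $\{w=u\}$ lies in the open set $\{\varphi<C+1\}$, on which $u=\varphi$. By Lemma~\ref{lem:contact}, the semipositive form $\gamma+\ddc w$ equals $\pi_j^*\theta$ almost everywhere on $\{w=u\}$ and is degenerate almost everywhere else. Using \eqref{eq:stokes}, we get
$$\alpha_j^n=\int_{X_j}(\gamma+\ddc w)^n\leq\int_{X_j}(\pi_j^*\theta)_+^n=\int_X\theta_+^n.$$
Letting $j\to\infty$ finishes the proof.
\end{proof}

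\section{The movable cone of a K\"ahler manifold}
\label{sec:movable}

The \emph{movable cone} $\calM\subset H^{n-1,n-1}(X,\RR)$ is the closed convex cone generated by the classes $\pi_*(\kappa_1\cdots\kappa_{n-1})$, where $\pi:X'\to X$ is a modification and the $\kappa_i$ are K\"ahler classes on the manifold $X'$. It is known that Theorem~\ref{thm:morse} implies the two theorems of this section, see \cite{BDPP, BFJ} and Boucksom's appendix to \cite{WittNystrom}. We follow their arguments and give the details for completeness.

We first recover the log concavity of the volume.

\begin{lemma}
\label{lem:concave}
If $\alpha$ and $\alpha'$ are big, then
$$\vol(\alpha+\alpha')^{1/n}\geq\vol(\alpha)^{1/n}+\vol(\alpha')^{1/n}.$$
\end{lemma}

\begin{proof}
Let $\mu$ be a smooth positive volume form of mass one. Theorems~\ref{thm:current} and~\ref{thm:formula} give closed positive currents $T\in\alpha$ and $T'\in\alpha'$ with $T_{\ac}^n\geq\vol(\alpha)\mu$ and $(T'_{\ac})^n\geq\vol(\alpha')\mu$. By Lemma~\ref{lem:linear} (i), the function $A\mapsto(A^n/\mu)^{1/n}$ is superadditive on semipositive forms. Apply this to $T_{\ac}+T'_{\ac}$ and integrate.
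\end{proof}

\begin{theorem}
\label{thm:diff}
The volume is of class $C^1$ on the big cone of a compact K\"ahler manifold. For every big class $\alpha$ there is a class $c(\alpha)\in\calM$ such that
$$\frac{d}{dt}\Big|_{t=0}\vol(\alpha+t\xi)=n\,c(\alpha)\cdot\xi$$
for all classes $\xi$. Moreover, $c(\alpha)\cdot\alpha=\vol(\alpha)$, and $c(\alpha)=\lim_j\pi_{j*}(\alpha_j^{n-1})$ for every sequence as in {\upshape(V2)}.
\end{theorem}

\begin{proof}
Fix $\xi$, and choose a K\"ahler class $\kappa$ such that $\kappa-\alpha$ and $\kappa\pm\xi$ are K\"ahler. We use the same letters for the pullbacks of $\kappa$ and $\xi$ to $X_j$. The classes $\alpha_j$, $\kappa$ and $\kappa\pm\xi$ are nef, and subtracting any one of them from $2\kappa$ leaves a pseudoeffective class. Replacing one factor at a time, we see that any product of $n$ of them lies between $0$ and $2^n\kappa^n$. In particular, $\alpha_j^{n-1}\cdot\xi$ is bounded. Since $\xi$ is arbitrary, the sequence $\pi_{j*}(\alpha_j^{n-1})$ is bounded. Let $c\in\calM$ be any of its limit points.

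For $0\leq t\leq1$, apply Theorem~\ref{thm:morse} on $X_j$ to the nef classes $\alpha_j+t(\kappa\pm\xi)$ and $t\kappa$. Expanding in $t$ gives
$$\vol(\alpha\pm t\xi)\geq\vol(\alpha_j\pm t\xi)\geq\alpha_j^n\pm nt\,\alpha_j^{n-1}\cdot\xi-Ct^2,$$
where $C$ depends only on $n$ and $\kappa^n$. Passing to the limit along a subsequence, we obtain
\begin{equation}
\label{eq:lower}
\vol(\alpha+t\xi)\geq\vol(\alpha)+nt\,c\cdot\xi-Ct^2\qquad\text{for }|t|\leq1.
\end{equation}

By Lemma~\ref{lem:concave}, $\vol^{1/n}$ is concave on the big cone. A concave function of one variable that is touched from below at an interior point by a differentiable function is differentiable there, with the same derivative. Hence \eqref{eq:lower} shows that $\vol(\alpha+t\xi)$ has derivative $n\,c\cdot\xi$ at $t=0$. This holds for all $\xi$, so the limit point $c=c(\alpha)$ is unique. A concave function whose partial derivatives exist everywhere on an open set is of class $C^1$ there. Finally, taking $\xi=\alpha$ and using homogeneity gives $c(\alpha)\cdot\alpha=\vol(\alpha)$.
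\end{proof}

The class $c(\alpha)$ is the movable intersection product $\langle\alpha^{n-1}\rangle$ of \cite{BDPP}, and the equality $c(\alpha)\cdot\alpha=\vol(\alpha)$ is the orthogonality relation for transcendental classes.

\begin{theorem}
\label{thm:duality}
On a compact K\"ahler manifold, a class $\xi$ is pseudoeffective if and only if $c\cdot\xi\geq0$ for all $c\in\calM$. In other words, $\calE$ and $\calM$ are dual cones.
\end{theorem}

\begin{proof}
The pullback of a pseudoeffective class by a modification is pseudoeffective, so it has nonnegative degree on products of K\"ahler classes. This proves one direction.

Conversely, suppose that $\xi$ is nonnegative on $\calM$ but not pseudoeffective. Fix a K\"ahler class $\kappa$, and let $s>0$ be the least number such that $\xi+s\kappa$ is pseudoeffective. For $\epsilon>0$, the class $\xi_\epsilon=\xi+(s+\epsilon)\kappa$ is big. Since $\xi+s\kappa$ is not big, $v_\epsilon=\vol(\xi_\epsilon)$ tends to zero with $\epsilon$ by (V1).

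Apply Lemma~\ref{lem:concave} to $\xi_\epsilon$ and $t\kappa$, and differentiate at $t=0$. By Theorem~\ref{thm:diff}, this gives
$$c(\xi_\epsilon)\cdot\kappa\geq v_\epsilon^{(n-1)/n}\vol(\kappa)^{1/n}.$$
On the other hand, $c(\xi_\epsilon)\in\calM$, so $c(\xi_\epsilon)\cdot\xi\geq0$ and
$$v_\epsilon=c(\xi_\epsilon)\cdot\xi_\epsilon\geq s\,c(\xi_\epsilon)\cdot\kappa.$$
Together these inequalities give $v_\epsilon\geq s^n\vol(\kappa)>0$ for all $\epsilon>0$, which is a contradiction.
\end{proof}

\end{document}
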